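\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbf{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\arsinh}{arsinh}

\title{\textbf{A sharp Berezin inequality of order one half and P\'olya's conjecture for cylinders}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Riesz mean of order $1/2$ of the Dirichlet eigenvalues is bounded by its Weyl term on every planar open set of finite area, with no assumption on the boundary or on the number of holes. The constant is sharp, and the inequality has a negative remainder of the correct order. As a consequence, P\'olya's conjecture for Dirichlet eigenvalues holds for every cylinder, and for every Cartesian product, in three dimensions.
\end{abstract}

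\section{\textbf{Introduction}}

P\'olya's conjecture asserts that the counting function of the Dirichlet Laplacian on an open set of finite volume never exceeds the leading term in Weyl's law. For general sets, sharp bounds have been available only after averaging: by the Berezin--Li--Yau inequality, the Riesz means of order $\gamma\geq1$ are bounded by their Weyl terms. Here we lower the order to $\gamma=1/2$ for all planar sets. This is exactly what is needed to settle the conjecture for cylinders over an arbitrary planar base. The difficulty is that $t\mapsto(\lambda-t)_+^{\gamma}$ is not convex when $\gamma<1$, and the classical proofs depend on convexity.

Throughout, $\Omega\subset\R^2$ is an open set of finite area $|\Omega|$, its Dirichlet eigenvalues are $\lambda_1\leq\lambda_2\leq\cdots$, and $N(\lambda)=\#\{j:\lambda_j<\lambda\}$. For another open set $D$ we write $\lambda_j(D)$ and $N_D$. The positive part of a number or of a self-adjoint operator $T$ is $T_+$, and $\|T\|_{\mathrm{tr}}$ is the trace norm. We state the application first, since it needs no further notation.

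\begin{corollary}
Let $\Omega\subset\R^2$ be any open set of finite area. Let $D=\Omega\times J$, where $J\subset\R$ is open and has finite measure, or let
\[
D=\{(x,y,z):(x,y)\in\Omega,\ h(x,y)<z<h(x,y)+L\},
\]
where $L>0$ and $h$ is continuous on $\Omega$. Then
\begin{equation}\label{polya}
\lambda_k(D)\geq\Big(\frac{6\pi^2k}{|D|}\Big)^{2/3}\qquad\text{for all }k\geq1.
\end{equation}
In particular, P\'olya's conjecture holds for all right and oblique cylinders in $\R^3$.
\end{corollary}

We measure the boundary of $\Omega$ through the horizontal sections $\Omega_y=\{x:(x,y)\in\Omega\}$. Let $\ell(x,y)$ be the length of the component of $\Omega_y$ that contains $x$, and put
\begin{equation}\label{P}
P(\lambda)=\int_\Omega\min\Big\{\sqrt\lambda,\frac1{\ell(x,y)}\Big\}dx\,dy
=\int_{\R}\sum_{I}\min\{1,\sqrt\lambda\,|I|\}\,dy,
\end{equation}
where $I$ runs over the components of $\Omega_y$. The function $P$ is finite and nondecreasing. If $\Omega$ is bounded and smooth, with unit normal $\nu$, then $P(\lambda)\to\frac12\int_{\partial\Omega}|\nu_x|$ as $\lambda\to\infty$. Our first theorem limits the amount by which P\'olya's inequality could fail in the plane.

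\begin{theorem}
For every open set $\Omega\subset\R^2$ of finite area and every $\lambda>0$,
\begin{equation}\label{count}
N(\lambda)\leq\frac1{4\pi}\Big(\lambda|\Omega|+\frac{16}5\sqrt\lambda\,P(\lambda)\Big).
\end{equation}
\end{theorem}

The constant $16/5$ is small enough for the error term to be absorbed after half an integration in $\lambda$. This gives our main result.

\begin{theorem}
For every open set $\Omega\subset\R^2$ of finite area and every $\lambda>0$,
\begin{equation}\label{main}
\sum_j(\lambda-\lambda_j)_+^{1/2}\leq\frac{|\Omega|}{6\pi}\lambda^{3/2}-\frac1{2000}\lambda P(\lambda).
\end{equation}
The constant $1/(6\pi)$ is sharp for every nonempty $\Omega$.
\end{theorem}

Corollary 1 follows from Theorem 2 by separation of variables and tiling.

\section{\textbf{Some related literature}}

For $D\subset\R^d$ and $\gamma\geq0$, consider the inequality
\begin{equation}\label{berezin}
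\sum_{\lambda_j(D)<\lambda}(\lambda-\lambda_j(D))^{\gamma}\leq
\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\Gamma(\gamma+1+d/2)}|D|\lambda^{\gamma+d/2}.
\end{equation}
By Weyl's law the constant cannot be lowered. If \eqref{berezin} holds for one exponent and all $\lambda$, then integration in $\lambda$ gives it for all larger exponents \cite{AL}. The case $\gamma=0$ is P\'olya's conjecture, which he proved for tiling domains \cite{Po}. The case $\gamma=1$ is due to Berezin \cite{Be} and to Li and Yau \cite{LY}. Frank and Larson showed that in each dimension some $\gamma<1$ is admissible for all convex sets; see their survey \cite{FL}. We know of no result in the literature that gives \eqref{berezin} with $\gamma<1$ for all open sets in a dimension $d\geq2$. Theorem 2 gives it for $d=2$ and all $\gamma\geq1/2$.

Filonov, Levitin, Polterovich and Sher \cite{FLPS} proved the conjecture for balls. Recently Tang and Wang \cite{TW} proved it for bounded simply connected planar domains, and Baur \cite{Ba} refined their inequality to an identity for rectifiable Jordan domains. Their theorem implies \eqref{berezin} for these domains and \eqref{polya} for cylinders over them. Its proof exhausts the domain by conformal images of discs, and does not apply to domains with holes. For arbitrary bounded planar sets, Speciel \cite{Sp} obtained $\lambda_k\geq\frac23\cdot4\pi k/|\Omega|$, two thirds of the conjectured bound.

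Laptev \cite{La} proved that a product satisfies the conjecture if a factor of dimension at least two does. His argument applies \eqref{berezin} to the other factor, with $\gamma$ equal to half the dimension of the first. An interval would require $\gamma=1/2$, so cylinders were left open. Freitas and Salavessa \cite{FS} point out this gap and improve the Li--Yau constant for general cylinders, and He and Wang \cite{HW} prove the conjecture for sufficiently thin products. Letting $L\to\infty$ shows that the conjecture for all the cylinders $\Omega\times(0,L)$ is in fact equivalent to \eqref{berezin} for $\Omega$ with $\gamma=1/2$; compare \cite{FL}.

Our proofs use three known tools. The first is the oscillation theory of matrix trigonometric systems, developed by Barrett \cite{Bar}, Reid \cite{Re} and Etgen \cite{Et}. As in \cite{TW}, the Weyl term appears as the total rotation of a monotone family of unitary operators. The second is the Lieb--Thirring inequality of Laptev and Weidl \cite{LW}, applied to the sections of a domain as in Weidl \cite{We}. The third consists of the commutator sum rules of Harrell and Stubbe \cite{HS}, together with a Bessel inequality that is equivalent to the positivity used by Speciel \cite{Sp}. The new steps are Lemma 3, which treats sections with any number of components, and Lemma 5, which compares most of the mean of order $1/2$ with a mean of order $2$ at no loss in the leading term.

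\textbf{Remark 1.} By Laptev's theorem and Corollary 1, the conjecture also holds for $D\times G$, where $D$ is as in Corollary 1 and $G\subset\R^m$ is any open set of finite measure.

\textbf{Remark 2.} For smooth bounded $\Omega$ the remainder in \eqref{main} has order $\lambda$, which is the order of the second term in the Weyl expansion. We make no claim that $1/2000$ or $16/5$ is optimal.

\section{\textbf{Proof of Theorem 1}}

We begin with a reduction that serves for both theorems. Write $\Omega$ as an increasing union of sets $\Omega^{(m)}$, each a finite union of bounded open rectangles with sides parallel to the axes. Every compact subset of $\Omega$ lies in some $\Omega^{(m)}$. Hence $\lambda_j(\Omega^{(m)})$ decreases to $\lambda_j$, and the chord lengths of $\Omega^{(m)}$ increase pointwise to $\ell$. By dominated convergence in the first formula of \eqref{P}, the values of $P(\lambda)$ converge too. So we may assume that $\Omega$ is such a finite union. Then $\Omega_y$ is a finite union of bounded intervals, and it is piecewise constant in $y$. By scaling it suffices to treat $\lambda=1$.

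We will compare the Laplacian with a system of ordinary differential equations in $y$. The following oscillation bound is of classical type \cite{Bar,Re,Et}.

\begin{lemma}
Let $H(y)$, $0<y<b$, be a positive definite Hermitian $m\times m$ matrix that is constant on each of finitely many subintervals. If the form
\[
\int_0^b\big(\langle\varphi',H^{-1}\varphi'\rangle-\langle\varphi,H\varphi\rangle\big)dy
\]
is negative definite on an $N$-dimensional subspace of $H^1_0((0,b);\mathbf{C}^m)$, then $N\leq\frac1\pi\int_0^b\Tr H\,dy$.
\end{lemma}

\emph{Proof of Lemma 1.} By the min-max principle, the problem
\[
-(H^{-1}\varphi')'=k^2H\varphi,\qquad\varphi(0)=\varphi(b)=0,
\]
has at least $N$ eigenvalues with $0<k<1$, counted with multiplicity. For an eigenfunction put $\chi=(kH)^{-1}\varphi'$. Then $\chi$ is continuous and $(\chi\pm i\varphi)'=\pm ikH(\chi\pm i\varphi)$. Let $H$ take the values $H_1,\dots,H_r$ on consecutive intervals of lengths $b_1,\dots,b_r$. The boundary conditions give $U(k)\chi(0)=\chi(0)$, where
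\[
U(k)=e^{ikb_1H_1}\cdots e^{ikb_rH_r}\,e^{ikb_rH_r}\cdots e^{ikb_1H_1}.
\]
Since $\chi(0)$ determines $\varphi$, we get $N\leq\sum_{0<k<1}\dim\ker(U(k)-1)$.

The unitary matrices $U(k)$ are analytic in $k$. By Rellich's theorem \cite[Chapter II]{Ka} they have analytic orthonormal eigenvectors $e_j(k)$ and eigenvalues $e^{i\vartheta_j(k)}$, with $\vartheta_j(0)=0$. The matrix $B=-iU'U^{-1}$ is a sum of unitary conjugates of $b_1H_1,\dots,b_rH_r$, each occurring twice. Thus $\vartheta_j'=\langle e_j,Be_j\rangle>0$ and $\sum_j\vartheta_j(1)=2\int_0^b\Tr H$. Each $\vartheta_j$ meets $2\pi\mathbf{Z}$ at most $\vartheta_j(1)/2\pi$ times in $(0,1)$, and the lemma follows. \qed

\medskip
We also need an estimate for one fixed integral operator on $\mathcal H=L^2(0,\pi)$.

\begin{lemma}
The operator $K$ on $\mathcal H$ with kernel
\[
K(\theta,\theta')=\cos\theta\,\frac{\sin\theta-\sin\theta'}{\sin\theta+\sin\theta'}
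\]
is trace class, and $\frac2\pi\|K\|_{\mathrm{tr}}<1.105$.
\end{lemma}

\emph{Proof of Lemma 2.} Put $\delta=\log\sin\theta-\log\sin\theta'$, so that $K=\cos\theta\tanh(\delta/2)$. We use the formulas
\[
\int_{\R}\frac{\sin k\delta}{\sinh\pi k}dk=\tanh\frac\delta2,\qquad
\int_{\R}\frac{k\,dk}{\sinh\pi k}=\frac12,\qquad
\int_{\R}\frac{\sin^2k\delta}{k\sinh\pi k}dk=\log\cosh\delta.
\]
The first is standard, and the others follow from it by differentiation and integration in $\delta$. The kernel $\cos\theta\sin k\delta$ has rank at most two, so its trace norm is at most $\sqrt2$ times its Hilbert--Schmidt norm. The triangle inequality and the Cauchy--Schwarz inequality in $k$ therefore give
\[
\|K\|_{\mathrm{tr}}^2\leq\int_0^\pi\!\!\int_0^\pi\cos^2\theta\,
\log\frac{\sin^2\theta+\sin^2\theta'}{2\sin\theta\sin\theta'}\,d\theta'd\theta.
\]
For $t\geq0$ we have $\int_0^\pi\log(t^2+\sin^2\theta')d\theta'=2\pi(\arsinh t-\log2)$. So the right side equals
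\[
\pi\int_0^{\pi/2}(1+\cos2\theta)\big(2\arsinh(\sin\theta)-2\log2-\log\sin\theta\big)d\theta.
\]
On $(0,\pi/2)$, the integrals of $\arsinh(\sin\theta)$ against $1$ and $\cos2\theta$ are Catalan's constant $\mathsf G=0.915965\ldots$ and $\frac12-\frac\pi4$. Those of $\log\sin\theta$ are $-\frac\pi2\log2$ and $-\frac\pi4$. Hence
\[
\frac4{\pi^2}\|K\|_{\mathrm{tr}}^2\leq\frac{8\mathsf G+4}\pi-2\log2-1<1.22<1.105^2,
\]
as claimed. \qed

\medskip
Let $\hat u$ be the unitary Fourier transform on $\R$. Let $Y$ and $X$ be the Fourier multipliers with symbols $(1-\xi^2)_+^{1/2}$ and $(\xi^2-1)_+^{1/2}$. With $L^2(\R)$ norms,
\[
Q(u):=\|u'\|^2-\|u\|^2=\|Xu\|^2-\|Yu\|^2,\qquad u\in H^1(\R).
\]
For $\psi\in\mathcal H$ and $u\in L^2(\R)$ define
\[
a_\psi(x)=\frac1{\sqrt{2\pi}}\int_0^\pi\psi(\theta)e^{ix\cos\theta}d\theta,\qquad
(Cu)(\theta)=\sin\theta\,\hat u(\cos\theta).
\]
The map $C:L^2(\R)\to\mathcal H$ is bounded, and $C^*\psi=a_{\psi\sin\theta}$. If $\psi=Cu$, then $a_\psi$ is the part of $u$ with frequencies in $[-1,1]$, and $C^*\psi=Yu=Ya_\psi$. For fixed $x$, the functionals $\psi\mapsto a_\psi(x)$ and $\psi\mapsto C^*\psi(x)$ have squared norms $1/2$ and $1/4$.

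\begin{lemma}
Let $S\subset\R$ be a finite union of disjoint bounded open intervals $I$. There is a trace class operator $H_S\geq0$ on $\mathcal H$ such that
\begin{align}
\int_S|C^*\psi|^2dx&\leq\langle\psi,H_S\psi\rangle\qquad\text{for }\psi\in\mathcal H,\label{H1}\\
-Q(u)&\leq\langle Cu,H_SCu\rangle\qquad\text{for }u\in C_c^\infty(S),\label{H2}\\
4\Tr H_S&\leq|S|+\frac{16}5\sum_I\min\{1,|I|\}.\label{H3}
\end{align}
\end{lemma}

\emph{Proof of Lemma 3.} Let $S_1$ be the union of the intervals of length at least $1$, let $n$ be their number, and let $S_2=S\setminus S_1$. Put
\[
v(x)=\big(1-\operatorname{dist}(x,S_1)/\sqrt2\,\big)_+^2,
\]
with $v=0$ if $n=0$. Since the long intervals have $2n$ ends,
\begin{equation}\label{v}
\int v\leq|S_1|+\frac{2\sqrt2}3n,\qquad\frac12\int|v'|^2\leq\frac{2\sqrt2}3n,\qquad\int|v'|\leq2n.
\end{equation}

Given $u\in C_c^\infty(S)$, write $u=u_1+u_2$ with $u_j$ supported in $S_j$. Put $\psi=Cu$, $a=a_\psi$ and $g=\frac12(1-v)a$. The function $g\in H^1(\R)$ vanishes on $S_1$, so $Q(u_1-g)=Q(u_1)+Q(g)$. Also $Q(u_2)\geq(\pi^2-1)\|u_2\|^2$ and $\|Yu_2\|\leq\|u_2\|$. Completing the square in $u_2$, we find
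\begin{align*}
-Q(u)&\leq\|Y(u-g)-Yu_2\|^2+Q(g)-(\pi^2-1)\|u_2\|^2\\
&\leq\|Y(u-g)\|^2+Q(g)+\frac1{\pi^2-2}\int_{S_2}|Y^2(u-g)|^2.
\end{align*}
Because $Yu=Ya$ and $Xa=0$, this reads
\begin{equation}\label{split}
-Q(u)\leq\operatorname{Re}\langle Y^2a,va\rangle+\frac14\|X(va)\|^2
+\frac1{\pi^2-2}\int_{S_2}\Big|\eta*\Big(\frac{1+v}2a\Big)\Big|^2,
\end{equation}
where $\eta$ is the convolution kernel of $Y^2$. We regard the three terms as quadratic forms in $\psi\in\mathcal H$ and estimate their traces.

The first term equals $\int v|C^*\psi|^2+\langle\psi,T_1\psi\rangle$, where
\[
T_1(\theta,\theta')=\frac{(\sin\theta-\sin\theta')^2}{4\pi}\int v(x)e^{-ix(\cos\theta-\cos\theta')}dx.
\]
The function $(\sin\theta-\sin\theta')^2/(\cos\theta-\cos\theta')$ is the kernel of $K^*-K$. If $M_x$ denotes multiplication by $e^{ix\cos\theta}$, an integration by parts gives
\[
T_1=\frac1{4\pi i}\int v'(x)\,M_x^*(K^*-K)M_x\,dx.
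\]
Since $K$ is real, $\Tr T_1=0$. By \eqref{v} and Lemma 2,
\begin{equation}\label{T1}
4\Tr(T_1)_+=2\|T_1\|_{\mathrm{tr}}\leq\frac{2n}\pi\|K\|_{\mathrm{tr}}\leq1.105\,n.
\end{equation}

The second term is $\langle\psi,T_2\psi\rangle$ with $T_2\geq0$ and
\[
4\Tr T_2=\frac1{2\pi}\int\kappa(\xi)|\hat v(\xi)|^2d\xi,\qquad
\kappa(\xi)=\int_0^\pi\big((\xi+\cos\theta)^2-1\big)_+d\theta.
\]
We claim that
\begin{equation}\label{kappa}
\kappa(\xi)\leq\pi\xi^2+\frac2{\sqrt\pi}\int_\pi^\infty\frac{1-\cos\xi r}{r^{5/2}}dr.
\end{equation}
Both sides are even. For $\xi\geq1$ we have
\[
\kappa(\xi)=\pi\xi^2-\frac\pi2+\int_{\pi/2}^\pi\big(1-(\xi+\cos\theta)^2\big)_+d\theta\leq\pi\xi^2.
\]
For $0\leq\xi\leq1$ substitute $t=1-\cos\theta$. The function $(\xi+2-t)/\sqrt{2-t}$ decreases on $[0,\xi]$, so
\[
\kappa(\xi)=\int_0^\xi\frac{(\xi-t)(\xi+2-t)}{\sqrt{t(2-t)}}dt
\leq\frac43\xi^{3/2}\,\frac{\xi+2}{\sqrt2}\leq\frac{4\sqrt2}3\xi^{3/2}+\xi^2.
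\]
Now $\frac{4\sqrt2}3\xi^{3/2}=\frac2{\sqrt\pi}\int_0^\infty(1-\cos\xi r)r^{-5/2}dr$, and the range $0<r<\pi$ contributes at most $2\xi^2$. This proves \eqref{kappa}. Since $0\leq v\leq1$,
\[
\int(1-\cos\xi r)|\hat v|^2d\xi=\frac12\|v(\cdot+r)-v\|^2\leq\frac r2\int|v'|\leq nr.
\]
It follows that
\begin{equation}\label{T2}
4\Tr T_2\leq\frac12\int|v'|^2+\frac{2n}{\pi^2}\leq\Big(\frac{2\sqrt2}3+\frac2{\pi^2}\Big)n.
\end{equation}

The third term is $\langle\psi,T_3\psi\rangle$ with $T_3\geq0$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\|\eta\|_{L^1}^2\leq\pi\int(1+x^2)\eta^2dx=\frac12\Big(\frac{16}{15}+\frac83\Big)<2.
\]
So for each $x$ the functional $\psi\mapsto\big(\eta*(\frac{1+v}2a_\psi)\big)(x)$ has norm at most $1$, and $4\Tr T_3\leq4|S_2|/(\pi^2-2)\leq|S_2|$.

Define $H_S=C(v+1_{S_2})C^*+(T_1)_++T_2+T_3$. Then \eqref{H1} holds because $v+1_{S_2}\geq1_S$, and \eqref{H2} follows from \eqref{split}. The first summand has trace $\frac14(\int v+|S_2|)$. By \eqref{v}, \eqref{T1} and \eqref{T2},
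\[
4\Tr H_S\leq|S|+\Big(\frac{4\sqrt2}3+\frac2{\pi^2}+1.105\Big)n+|S_2|.
\]
The coefficient of $n$ is less than $1.886+0.203+1.105<16/5$, which gives \eqref{H3}. \qed

\medskip
\emph{Proof of Theorem 1.} After a translation, $\Omega\subset\R\times(0,b)$. Put $H(y)=H_{\Omega_y}$. Choose a subspace $\mathcal L\subset C_c^\infty(\Omega)$ of dimension $N(1)$ on which $\int(|\nabla u|^2-|u|^2)$ is negative definite. For nonzero $u\in\mathcal L$ let $\psi(y)=C(u(\cdot,y))$. By \eqref{H2},
\begin{equation}\label{strict}
\int_\Omega|u_y|^2<\int_0^b\langle\psi,H\psi\rangle dy.
\end{equation}
As $\mathcal L$ is finite dimensional, there is an orthogonal projection $\Pi$ of finite rank in $\mathcal H$ such that \eqref{strict} remains true, for all nonzero $u\in\mathcal L$, with $\varphi=\Pi\psi$ in place of $\psi$. For $\varepsilon>0$ put $H_\varepsilon=\Pi H\Pi+\varepsilon$ on the range of $\Pi$. The function $u_y(\cdot,y)$ is supported in $\Omega_y$. So for $\chi$ in the range of $\Pi$, inequality \eqref{H1} gives
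\[
|\langle\varphi',\chi\rangle|^2=|\langle u_y(\cdot,y),C^*\chi\rangle|^2
\leq\|u_y(\cdot,y)\|^2\langle\chi,H_\varepsilon\chi\rangle.
\]
Taking $\chi=H_\varepsilon^{-1}\varphi'$ and integrating, we obtain
\[
\int_0^b\langle\varphi',H_\varepsilon^{-1}\varphi'\rangle dy\leq\int_\Omega|u_y|^2
<\int_0^b\langle\varphi,H_\varepsilon\varphi\rangle dy.
\]
In particular $u\mapsto\varphi$ is injective. We apply Lemma 1 and let $\varepsilon\to0$ to get $N(1)\leq\frac1\pi\int_0^b\Tr H\,dy$. Together with \eqref{H3} and \eqref{P}, this is \eqref{count} for $\lambda=1$. \qed

\section{\textbf{Proof of Theorem 2}}

As before, $\Omega$ is a finite union of rectangles and $\lambda=1$. We split the weight $(1-t)^{-1/2}$ on $(0,1)$ into a bounded part and a part supported near $t=1$. The bounded part is
\[
w(t)=\begin{cases}(1-t)^{-1/2},&0\leq t\leq\frac89,\\[2pt]
\frac92t-1,&\frac89\leq t\leq1.\end{cases}
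\]
This function is continuous, and $w(t)\leq(1-t)^{-1/2}$, because the latter has slope at least $27/2$ beyond $8/9$. Direct integration gives
\begin{equation}\label{w}
\int_0^1w\,dt=\frac{61}{36},\qquad A:=\int_0^1tw\,dt=\frac{251}{243}.
\end{equation}
Let $f(t)=\int_t^1w$ for $0\leq t\leq1$ and $f(t)=0$ for $t>1$. Then $\int_0^\infty f=A$, and
\begin{equation}\label{decomp}
2\sum_j(1-\lambda_j)_+^{1/2}=\sum_jf(\lambda_j)+\int_0^1\big((1-t)^{-1/2}-w(t)\big)N(t)\,dt.
\end{equation}
Theorem 1 bounds the last integral with a positive error. The next two lemmas bound the sum of the $f(\lambda_j)$ with a negative error that is slightly larger in size. The first is an explicit case of Weidl's argument \cite{We}.

\begin{lemma}
We have
\[
\frac1{243}\sum_j(9-\lambda_j)_+^2\leq\frac1{4\pi}\Big(|\Omega|-\frac{24}{25}P(1)\Big).
\]
\end{lemma}

\emph{Proof of Lemma 4.} The theorem of Laptev and Weidl \cite[Theorem 3.1]{LW}, in dimension one and with exponent two, says the following. If $V(y)\geq0$ is a measurable family of compact operators on a separable Hilbert space, then the sum of the squares of the negative eigenvalues of $-\partial_y^2-V(y)$ is at most $\frac8{15\pi}\int_{\R}\Tr V(y)^{5/2}dy$.

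Take $V(y)=(9+\partial_x^2)_+$, with Dirichlet conditions on $\Omega_y$, extended by zero to $L^2(\R)$. On $C_c^\infty(\Omega)$ we have $-\Delta-9\geq-\partial_y^2-V$ as forms. By the min-max principle,
\[
\frac1{243}\sum_j(9-\lambda_j)_+^2\leq\frac8{15\pi}\int_{\R}\sum_IZ\Big(\frac{3|I|}\pi\Big)dy,
\qquad Z(r)=\sum_{j\geq1}\Big(1-\frac{j^2}{r^2}\Big)_+^{5/2}.
\]
It suffices to show that $Z(3|I|/\pi)\leq\frac{15}{32}|I|-\frac9{20}\min\{1,|I|\}$. This is clear when $3|I|\leq\pi$, since then the left side is zero. So we need
\begin{equation}\label{e}
e(r):=\frac{5\pi}{32}r-Z(r)\geq\frac9{20}\qquad\text{for }r\geq1.
\end{equation}
Poisson's summation formula gives
\[
e(r)=\frac12-\frac{15}{8\pi^2r^2}\sum_{m\geq1}\frac{J_3(2\pi mr)}{m^3}.
\]
The Bessel function satisfies $|J_3|\leq1/\sqrt2$ on $\R$, so $e(r)\geq0.5-0.041$ for $r\geq2$. On $[1,2]$ we have $Z'(r)=5(r^{-2}-r^{-4})^{3/2}$, so $e$ is concave on $[1,\sqrt2]$ and convex on $[\sqrt2,2]$. Since $e(\sqrt3)>0.487$ and $|e'(\sqrt3)|<0.04$, the tangent at $\sqrt3$ shows that $e>0.47$ on $[\sqrt2,2]$. Finally $e(1)>0.49$, and concavity gives $e>0.47$ on $[1,\sqrt2]$. This proves \eqref{e}. \qed

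\medskip
The two sides of the next inequality have the same Weyl term, since $\int_0^9(9-t)^2dt=243$. The function $f$ is not convex.

\begin{lemma}
We have
\[
\sum_jf(\lambda_j)\leq\frac A{243}\sum_j(9-\lambda_j)_+^2.
\]
\end{lemma}

\emph{Proof of Lemma 5.} Let $u_j$ be real orthonormal eigenfunctions, and put
\[
s_j=\frac1{\lambda_j},\qquad m_{jk}=m_{kj}=\Big|\int_\Omega u_k\nabla u_j\Big|^2.
\]
Parseval's identity gives $\sum_km_{jk}=\lambda_j$. The function $xu_j$ belongs to the domain of the Dirichlet Laplacian, and $(-\Delta-\lambda_j)(xu_j)=-2\partial_xu_j$. Hence
\[
(\lambda_k-\lambda_j)\int xu_ju_k=-2\int u_k\partial_xu_j,\qquad-2\int xu_j\partial_xu_j=1,
\]
and likewise in $y$. So $m_{jk}=0$ when $\lambda_k=\lambda_j$, and we omit such terms from all sums. Parseval's identity also gives $\sum_km_{jk}/(\lambda_k-\lambda_j)=1/2$. Lastly, the functions $\lambda_k^{-1/2}(\partial_x+i\partial_y)u_k$ are orthonormal in $L^2(\Omega)$, so $\sum_km_{jk}/\lambda_k\leq1$ by Bessel's inequality for $u_j$. These three facts imply
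\begin{equation}\label{rules}
\sum_km_{jk}=\frac1{s_j},\qquad\sum_k\frac{m_{jk}}{s_j-s_k}=\frac3{2s_j^2},\qquad
\sum_km_{jk}(s_j-s_k)\geq0.
\end{equation}

Put $\tilde f(t)=f(t)-\frac A{243}(9-t)_+^2$. For $s>0$ define
\[
\Phi(s)=s^3\int_0^{1/s}\tilde f\,dt,\qquad
\Gamma(s)=\begin{cases}A(s-\frac18)_+,&s\leq1,\\0,&s>1.\end{cases}
\]
Then $\tilde f(1/s)=3s^{-2}\Phi(s)-s^{-1}\Phi'(s)$ and $\Gamma\geq0$. By \eqref{rules},
\[
\sum_j\tilde f(\lambda_j)\leq\sum_{j,k}m_{jk}
\Big(\frac{2\Phi(s_j)}{s_j-s_k}-\Phi'(s_j)+(s_j-s_k)\Gamma(s_j)\Big).
\]
Both $\Phi$ and $\Gamma$ vanish for $s\leq1/9$. So only finitely many $j$ contribute, and the double sum converges absolutely. Grouping $(j,k)$ with $(k,j)$, we obtain
\begin{equation}\label{pairs}
\sum_j\tilde f(\lambda_j)\leq-\sum_{s_k<s_j}\frac{m_{jk}}{s_j-s_k}F(s_k,s_j),
\end{equation}
where
\begin{align*}
F(\sigma,\tau)={}&(\tau-\sigma)\big(\Phi'(\sigma)+\Phi'(\tau)\big)-2\big(\Phi(\tau)-\Phi(\sigma)\big)\\
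&-(\tau-\sigma)^2\big(\Gamma(\tau)-\Gamma(\sigma)\big).
\end{align*}
What remains is an elementary inequality.

\begin{lemma}
$F(\sigma,\tau)\geq0$ whenever $0<\sigma<\tau$.
\end{lemma}

\emph{Proof of Lemma 6.} Integration by parts gives
\begin{equation}\label{F}
F(\sigma,\tau)=\int_\sigma^\tau(s-\sigma)(\tau-s)\,d\Phi''(s)
-(\tau-\sigma)^2\big(\Gamma(\tau)-\Gamma(\sigma)\big).
\end{equation}
We first compute the measure $d\Phi''$. With $\Phi_0(s)=s^3\int_0^{1/s}f$ we have
\[
\Phi(s)=\Phi_0(s)-As^3+A\big(s-\tfrac19\big)_+^3,
\]
and $\Phi_0(s)=As^3$ for $s\leq1$. For $s>1$ and $t=1/s$,
\begin{align*}
\Phi_0''(s)&=\frac6t\int_0^tf-4f(t)-tw(t),\\
\rho(s):=\Phi_0'''(s)&=6\int_0^trw(r)\,dr-3t^2w(t)+t^3w'(t).
\end{align*}
For $t<8/9$ this gives $\rho=\int_0^tr^3w''(r)\,dr\geq0$. For $8/9<t<1$ it gives $\rho=6A-6>0$. The function $\Phi_0''$ is continuous except for a jump of $-w(1)=-7/2$ at $s=1$. Therefore
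\begin{equation}\label{measure}
d\Phi''=6A\,1_{(1/9,1)}\,ds-\frac72\delta_1+\rho\,1_{(1,\infty)}\,ds,\qquad\rho\geq0.
\end{equation}

We also need three moments of $\rho$. Since $f(t)=\frac{61}{36}-t-\frac14t^2-\cdots$ near $0$, the function
\[
R(s)=\Phi_0(s)-\frac{61}{36}s^2+\frac s2+\frac1{12}
\]
is, for large $s$, a convergent power series in $1/s$ with no constant term. As $R'''=\rho$ on $(1,\infty)$, the integrals $\int_0^\infty r^l\rho(1+r)\,dr$ for $l=0,1,2$ are
\begin{equation}\label{moments}
-R''(1+)=\frac{168}{243},\qquad R'(1)=\frac{51}{243},\qquad-2R(1)=\frac{38}{243}.
\end{equation}

\emph{Case 1: $\sigma>1$.} Here $\Gamma(\sigma)=\Gamma(\tau)=0$, and $F\geq0$ because $\rho\geq0$.

\emph{Case 2: $\tau\leq1$.} If $\tau\leq1/9$ then $F=0$. If $\sigma\geq1/9$, the integral in \eqref{F} is $A(\tau-\sigma)^3$, while $\Gamma(\tau)-\Gamma(\sigma)\leq A(\tau-\sigma)$. Otherwise put $\beta=(\tau-\frac19)/(\tau-\sigma)$. The integral in \eqref{F} is nonnegative, and after division by $A(\tau-\sigma)^2$ it equals
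\[
(\tau-\sigma)(3\beta^2-2\beta^3)=\tau-\frac19-\Big(\frac19-\sigma\Big)\beta(1-2\beta)
\geq\tau-\frac19-\frac1{72}=\tau-\frac18.
\]
So it is at least $(\tau-\sigma)^2\Gamma(\tau)$, and again $F\geq0$.

\emph{Case 3: $\sigma=1-p$ and $\tau=1+q$, with $0\leq p<1$ and $q>0$.} By \eqref{F} and \eqref{measure},
\begin{align*}
F={}&A\big(\tfrac78-p\big)_+(p+q)^2+6A\int_0^{\min\{p,8/9\}}(p-r)(q+r)\,dr-\frac72pq\\
&+\int_0^q(p+r)(q-r)\rho(1+r)\,dr.
\end{align*}
For $p>7/8$ we have $\partial_pF\geq(6A\cdot\frac78-\frac72)q>0$, so we may assume $p\leq7/8$. Put $z=pq$ and $d=q-p$. The last integral is nonnegative. It also decreases if we extend it to $(0,\infty)$, and the extended integral is given by \eqref{moments}, since $(p+r)(q-r)=z+dr-r^2$. Using $6\int_0^p(p-r)(q+r)\,dr=3p^2q+p^3$, we conclude that $243F\geq\max\{F_0,F_1\}$, where
\[
F_0=251\cdot\frac78\,d^2+(28-251d)z,\qquad F_1=F_0+168z+51d-38.
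\]
If $d\leq0$, then $F_0\geq0$. If $z\leq1/4$, then $F_0\geq0$ as well, because its discriminant as a polynomial in $d$ is $251z(251z-98)\leq0$. In the remaining case $d>0$ and $\frac14<z\leq\frac78(\frac78+d)$. For fixed $d$ the function $F_1$ is affine in $z$, so it suffices to check the endpoints. At $z=1/4$ we have $F_1=F_0+4+51d>0$. At $z=\frac78(\frac78+d)$ the terms in $d^2$ cancel, and
\[
F_1=\Big(\frac{49}{64}\cdot196-38\Big)+\Big(\frac78\cdot196+51-\frac{49}{64}\cdot251\Big)d
\geq112+30d>0.
\]
This completes the last case. \qed

\medskip
\emph{Proof of Lemma 5 continued.} By Lemma 6, the right side of \eqref{pairs} is nonpositive. Thus $\sum_j\tilde f(\lambda_j)\leq0$, which is the assertion. \qed

\medskip
\emph{Proof of Theorem 2.} Lemmas 4 and 5 give
\[
\sum_jf(\lambda_j)\leq\frac A{4\pi}\Big(|\Omega|-\frac{24}{25}P(1)\Big).
\]
By Theorem 1, $4\pi N(t)\leq t|\Omega|+\frac{16}5P(1)$ for $0<t\leq1$. By \eqref{w}, the nonnegative weight $(1-t)^{-1/2}-w(t)$ has integral $\frac{11}{36}$ and first moment $\frac43-A$. Substituting in \eqref{decomp}, we get
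\begin{align*}
8\pi\sum_j(1-\lambda_j)_+^{1/2}
&\leq\frac43|\Omega|-\Big(\frac{24}{25}\cdot\frac{251}{243}-\frac{11}{36}\cdot\frac{16}5\Big)P(1)\\
&=\frac43|\Omega|-\frac{28}{2025}P(1).
\end{align*}
Since $28/(8\pi\cdot2025)>1/2000$, this proves \eqref{main}. By Weyl's law, the left side of \eqref{main} is asymptotic to $|\Omega|\lambda^{3/2}/(6\pi)$ as $\lambda\to\infty$, so the leading constant is sharp. \qed

\medskip
\textbf{Remark 3.} We do not prove P\'olya's conjecture itself for planar domains with holes. The error in \eqref{count} is positive, and our argument compensates for it only after averaging in $\lambda$. Lemmas 3 and 4 also use the fact that the sections of $\Omega$ are one-dimensional, so the proof does not cover arbitrary bases of dimension three or more.

\section{\textbf{Proof of Corollary 1}}

Inequality \eqref{polya} is equivalent to
\begin{equation}\label{polyaN}
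N_D(\lambda)\leq\frac{|D|}{6\pi^2}\lambda^{3/2}\qquad\text{for all }\lambda>0.
\end{equation}
The eigenvalues of $\Omega\times(0,L)$ are $\lambda_j+\pi^2l^2/L^2$ with $j,l\geq1$. For each $j$, at most $\frac L\pi(\lambda-\lambda_j)_+^{1/2}$ of them lie below $\lambda$. By Theorem 2,
\[
N_{\Omega\times(0,L)}(\lambda)\leq\frac L\pi\sum_j(\lambda-\lambda_j)_+^{1/2}
\leq\frac{L|\Omega|}{6\pi^2}\lambda^{3/2}.
\]
Summing over the components of $J$ gives \eqref{polyaN} for $D=\Omega\times J$.

Now let $D=\{h<z<h+L\}$. We use P\'olya's tiling argument \cite{Po}. By exhausting $\Omega$ with relatively compact open subsets, we may assume that $|h|\leq c$ for some constant $c$. The $m$ vertical translates of $D$ by $0,L,\dots,(m-1)L$ are disjoint, and they lie in $\Omega\times(-c,c+mL)$. Domain monotonicity and the case already proved give
\[
mN_D(\lambda)\leq\frac{(mL+2c)|\Omega|}{6\pi^2}\lambda^{3/2}.
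\]
We divide by $m$ and let $m\to\infty$. Since $|D|=L|\Omega|$, this yields \eqref{polyaN}. An oblique cylinder has this form, with $h$ affine, when the $z$-axis is taken along its generators. \qed

\end{document}
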